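\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}[1]{\,{\rm e}^{#1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\caB}{{\mathcal B}}
\newcommand{\caE}{{\mathcal E}}
\newcommand{\caN}{{\mathcal N}}
\newcommand{\caS}{{\mathcal S}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\frg}{{\mathfrak g}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Exponential decay in 2D quantum systems]{Exponential decay of correlations in 2D quantum systems with non-abelian symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two-dimensional quantum lattice systems whose interactions have finite range and are invariant under a compact semisimple Lie group, such as SU(2). We prove that correlations of observables with no invariant component decay exponentially, at every positive temperature. The theorem applies to Heisenberg models with any spin and any signs of the couplings, to random loop models, and to the Hubbard and $t$-$J$ models.
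\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

The theorem of Mermin and Wagner \cite{MW} rules out magnetic order in the two-dimensional quantum Heisenberg model, but it leaves open how fast correlations decay. McBryan and Spencer \cite{MS} obtained a power-law bound for classical spins. Koma and Tasaki \cite{KT} did so for the Hubbard model; see also \cite{FU}. Benassi, Fr\"ohlich, and Ueltschi \cite{BFU} then proved a bound of order $d(x,y)^{-{\rm const}/\beta}$ for general quantum systems with a U(1) symmetry. One cannot hope for more than a power law in that generality, in view of the low-temperature phase of the XY model \cite{FS}. If the symmetry is non-abelian, the decay should instead be exponential at all positive temperatures. This prediction goes back to Polyakov \cite{Pol}. For quantum magnets it is discussed in \cite{CHN}, and it is recorded as an expectation in \cite[Section 2]{BFU}.

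Polyakov's prediction was recently proved for the classical nearest-neighbor O($n$) ferromagnet by OpenAI \cite{OAI}, and independently by Ding, Huang, and Yang \cite{DHY}. Both proofs pass through percolation representations of that model. For the classical $\bbR{\rm P}^2$ and $\bbR{\rm P}^3$ models, Oshikawa \cite{Osh} reports the bound $\exp(-{\rm const}\,\log^2 d(x,y))$ and leaves exponential decay open. On the quantum side, Bj\"ornberg and Ryan \cite{BR} obtained exponential decay for reflection-positive O($n$)-invariant models with large $n$. To our knowledge, no bound better than a power law was known for the quantum Heisenberg or Hubbard models at low temperature.

We prove exponential decay at all temperatures for every quantum system on a two-dimensional lattice with bounded finite-range interactions and a compact semisimple symmetry group. Translation invariance, reflection positivity, and correlation inequalities are not needed, so frustrated magnets and fermions are included. The argument also gives exponential decay for classical systems with such a symmetry, among them the models of \cite{Osh}.

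The proof has three parts. The first shows that the cost of twisting an annulus of size $\ell$ tends to zero as $\ell\to\infty$. Here we use the central idea of \cite{OAI}: a twist in the direction $[a,b]$ can be produced from rotations in the directions $a$ and $b$, on about $\log\ell$ different scales. We implement it by constructing orthogonal representatives of one current. The second part is a substitute for the Markov property. We show that an approximate local KMS condition passes from a linear functional to its positive and negative parts. The currents involved come from Hastings' quantum belief propagation \cite{Has}, and related approximate conditions appear in \cite{BCV}. The third part turns fast algebraic decay into exponential decay. It iterates local Ward identities, in the spirit of \cite{DLP,AS}, and replaces correlation inequalities by the fact that non-abelian currents are themselves charged.

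Sections \ref{sec spins}--\ref{sec tJ} contain the results for quantum spins, random loops, and the Hubbard and $t$-$J$ models. Section \ref{sec general} contains the general theorem and its proof. The examples are derived from it in Section \ref{sec proofs}, which ends with classical systems.

Some questions remain. Our bound on the correlation length is the exponential of a power of $\beta$, while $\e{{\rm const}\,\beta}$ is expected. The setting of \cite{BFU} also allows long-range interactions and arbitrary graphs with linearly growing perimeters; these are not treated here.

\section{Quantum spin systems}
\label{sec spins}

Throughout the article, $\Lambda$ is a finite subset of $\bbZ^2$, $d$ is the $\ell^\infty$ distance of $\bbZ^2$, and $R\geq1$ is an integer. The set of edges $\caE$ is any collection of pairs $\{x,y\}\subset\Lambda$ with $1\leq d(x,y)\leq R$. Portions of the square, triangular, hexagonal, and Kagom\'e lattices can all be realized in this way. We write
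\begin{equation}
\label{xi}
\xi(\beta)=\exp\bigl(C_0(1+\beta)^\kappa\bigr).
\end{equation}
Here $\kappa$ is an absolute constant, and each theorem specifies what $C_0$ depends on. It never depends on $\Lambda$, $\caE$, or $\beta$.

Let $\vec\caS_x=(\caS^1_x,\caS^2_x,\caS^3_x)$ be the spin-$s$ operators on $\bigotimes_{x\in\Lambda}\bbC^{2s+1}$, and let
\begin{equation}
\label{H spins}
H_\Lambda=-\sum_{\{x,y\}\in\caE}\sum_{k=1}^{2s}c_k(x,y)\bigl(\vec\caS_x\cdot\vec\caS_y\bigr)^k,\qquad c_k(x,y)\in[-1,1].
\end{equation}
The Gibbs state is $\langle\cdot\rangle=\Tr(\,\cdot\e{-\beta H_\Lambda})/\Tr\e{-\beta H_\Lambda}$.

\begin{theorem}
\label{thm spins}
There is $C_0=C_0(s,R)$ such that for all $\beta>0$, $x,y\in\Lambda$, and $i=1,2,3$,
\[
|\langle\caS^i_x\caS^i_y\rangle|\leq s^2\,\xi(\beta)\e{-d(x,y)/\xi(\beta)}.
\]
More generally, if $O_x$ and $O_y$ act on the sites $x$ and $y$, and $O_x$ is traceless, then
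\[
|\langle O_xO_y\rangle|\leq\|O_x\|\,\|O_y\|\,\xi(\beta)\e{-d(x,y)/\xi(\beta)}.
\]
\end{theorem}

The theorem covers the Heisenberg ferromagnet and antiferromagnet, and its second statement covers nematic correlations. It implies that the magnetic structure factor is bounded uniformly in the volume at every positive temperature.

\section{Random loop models}
\label{sec loops}

We recall the models of \cite{Toth,AN,Uel}. On $\caE\times[0,\beta]$, consider independent Poisson processes of crosses and double bars, with intensities $u$ and $1-u$. A trajectory moves vertically in $\Lambda\times[0,\beta]$, with periodic time, and traverses each marked edge that it meets. It keeps its vertical direction at a cross and reverses it at a double bar. Let $\bbP$ be the Poisson law weighted by $\theta^{\#{\rm loops}}$ and normalized. Write $x\leftrightarrow y$ if $(x,0)$ and $(y,0)$ lie on one loop.

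\begin{theorem}
\label{thm loops}
Assume one of the following: $\theta\geq3$ is an integer and $u\in[0,1]$; or $\theta=2$ and $u=1$; or $\theta=2$, $u=0$, and $(\Lambda,\caE)$ is bipartite. There is $C_0=C_0(\theta,R)$ such that for all $\beta>0$ and $x,y\in\Lambda$,
\[
\bbP(x\leftrightarrow y)\leq\xi(\beta)\e{-d(x,y)/\xi(\beta)}.
\]
\end{theorem}

When $\theta=2$ and $0<u<1$, the corresponding spin system has only an abelian continuous symmetry, and algebraic decay is expected at large $\beta$.

\section{The Hubbard model}
\label{sec Hubbard}

Let $c^\dagger_{\sigma,x}$ and $c_{\sigma,x}$, $\sigma=\uparrow,\downarrow$, be fermionic creation and annihilation operators. Set $n_{\sigma,x}=c^\dagger_{\sigma,x}c_{\sigma,x}$ and $n_x=n_{\uparrow,x}+n_{\downarrow,x}$. We consider
\begin{equation}
\label{H Hubbard}
\begin{split}
H_\Lambda={}&\sum_{\{x,y\}\in\caE}\Bigl(v_{xy}n_xn_y-t_{xy}\sum_\sigma\bigl(c^\dagger_{\sigma,x}c_{\sigma,y}+c^\dagger_{\sigma,y}c_{\sigma,x}\bigr)\Bigr)\\
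&+\sum_{x\in\Lambda}\bigl(U_xn_{\uparrow,x}n_{\downarrow,x}-\mu_xn_x\bigr).
\end{split}
\end{equation}
After a rescaling of $\beta$, all coefficients may be assumed to lie in $[-1,1]$.

\begin{theorem}
\label{thm Hubbard}
There is $C_0=C_0(R)$ such that for all $\beta>0$ and $x,y\in\Lambda$,
\begin{equation}
\label{fermion bound}
|\langle c^\dagger_{\uparrow,x}c_{\downarrow,x}c^\dagger_{\downarrow,y}c_{\uparrow,y}\rangle|,\ \ |\langle c^\dagger_{\sigma,x}c_{\sigma,y}\rangle|\ \leq\ \xi(\beta)\e{-d(x,y)/\xi(\beta)}.
\end{equation}
If $(\Lambda,\caE)$ is bipartite, $v_{xy}=0$, and $\mu_x=U_x/2$ (half filling), the same bound holds for $|\langle c^\dagger_{\uparrow,x}c^\dagger_{\downarrow,x}c_{\uparrow,y}c_{\downarrow,y}\rangle|$.
\end{theorem}

Away from half filling, the attractive model is expected to have algebraically decaying pair correlations at low temperature.

\section{The $t$-$J$ model}
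\label{sec tJ}

Define the spin of the electrons by $\caS^1_x+\ii\caS^2_x=c^\dagger_{\uparrow,x}c_{\downarrow,x}$ and $\caS^3_x=\frac12(n_{\uparrow,x}-n_{\downarrow,x})$. For $t,J\in[-1,1]$, we take the hamiltonian in the form used in \cite{BFU}:
\[
H_\Lambda=\sum_{\{x,y\}\in\caE}\Bigl(J\bigl(\vec\caS_x\cdot\vec\caS_y-\tfrac14n_xn_y\bigr)-\frac t2\sum_\sigma\bigl(c^\dagger_{\sigma,x}c_{\sigma,y}+c^\dagger_{\sigma,y}c_{\sigma,x}\bigr)\Bigr).
\]

\begin{theorem}
\label{thm tJ}
There is $C_0=C_0(R)$ such that \eqref{fermion bound} holds in the $t$-$J$ model for all $\beta>0$ and $x,y\in\Lambda$.
\end{theorem}

\section{General model with non-abelian symmetry}
\label{sec general}

Fix a finite-dimensional Hilbert space. To each $A\subset\bbZ^2$ we associate unital $*$-algebras of operators $\caB^+_A\subset\caB_A$, both increasing in $A$. We say that the elements of $\caB_A$ are \emph{supported} in $A$, and that those of $\caB_A^+$ are \emph{even}. For spin systems $\caB_A^+=\caB_A$. For fermions, $\caB_A^+$ consists of the even polynomials in the creation and annihilation operators of $A\cap\Lambda$.

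Let $G$ be a compact connected semisimple Lie group. Its Lie algebra $\frg$ satisfies $[\frg,\frg]=\frg$, and we equip it with an invariant Euclidean norm. Our assumptions are the following, for some constant $M$.
\begin{itemize}
\item[(a)] $\caB_A^+$ commutes with $\caB_{A'}$ whenever $A\cap A'=\emptyset$.
\item[(b)] Each site $x$ carries a unitary representation $U_x$ of $G$, with $U_x(\exp a)=\e{\ii S^a_x}$, $S_x^a\in\caB^+_{\{x\}}$, and $\|S^a_x\|\leq M|a|$. It is trivial if $x\notin\Lambda$.
\item[(c)] $H_\Lambda=\sum_{A\subset\Lambda}\Phi_A$, where $\Phi_A\in\caB^+_A$ is hermitian, $\|\Phi_A\|\leq M$, and $\Phi_A=0$ if ${\rm diam}(A)>R$.
\item[(d)] $[\Phi_A,\sum_{x\in A}S^a_x]=0$ for all $A$ and all $a\in\frg$.
\end{itemize}
With $U(g)=\prod_xU_x(g)$ and the normalized Haar measure $\dd g$, we set
\[
O^g=U(g)OU(g)^*,\qquad\overline O=\int_GO^g\,\dd g.
\]

\begin{theorem}
\label{thm general}
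Assume {\rm(a)--(d)}. There is $C_0=C_0(G,R,M)$ such that, with $\xi(\beta)$ as in \eqref{xi},
\begin{equation}
\label{main}
\bigl|\langle OO'\rangle-\langle\overline O\;\overline{O'}\rangle\bigr|\leq\xi(\beta)\,|A|\,\|O\|\,\|O'\|\e{-d(A,A')/\xi(\beta)}
\end{equation}
for all $\beta>0$, all nonempty finite sets $A,A'$, and all $O\in\caB_A$, $O'\in\caB_{A'}$.
\end{theorem}

In particular, $\langle OO'\rangle$ decays exponentially whenever $\overline O=0$. Several spins may share a site. Two-point functions in periodic boxes are therefore covered too: fold the torus by $y\mapsto(|y_1-x_1|,|y_2-x_2|)$, which preserves distances to $x$.

We now turn to the proof. We absorb $\beta$ into the interaction, so that $H=\sum_A\Phi_A$ stands for $\beta H_\Lambda$. The letter $C$ denotes constants that may change from line to line and are bounded as $C_0(1+\beta)^\kappa$, with $C_0=C_0(G,R,M)$ and $\kappa$ absolute. The symbol $O(\cdot)$ refers to such constants and to the operator norm. The elements $a,b\in\frg$ have norm at most $C$.

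Let $D_z(r)=\{y\in\bbZ^2:d(y,z)\leq r\}$. From now on, an \emph{edge} $e$ is a nearest-neighbor pair $(x,x')$ of $\bbZ^2$ oriented in a positive coordinate direction. We identify it with $x$ when measuring distances or evaluating functions, and we set $\nabla_e\psi=\psi(x')-\psi(x)$. We also write
\[
X\circ Y=\tfrac12(XY+YX),\qquad\delta^a_\psi X=\ii\Bigl[\sum_x\psi(x)S^a_x,X\Bigr],\qquad\delta^a=\delta^a_1 .
\]
Every $g\in G$ equals $\exp a$ with $|a|\leq C$, and then $Y^g-Y=\int_0^1\delta^a(Y^{\exp ta})\dd t$. Hence, for any linear functional $\varphi$ and any $Y\in\caB_A$,
\begin{equation}
\label{average}
|\varphi(Y-\overline Y)|\leq C\|Y\|\sup\bigl\{|\varphi(\delta^aY')|:\ |a|=1,\ Y'\in\caB_A,\ \|Y'\|\leq1\bigr\}.
\end{equation}

\subsection*{Currents and Ward identities}

For $D\subset\bbZ^2$, let $H_D=\sum_{A\subset D}\Phi_A$, $\ad_D=[H_D,\cdot\,]$, and $\tau^D_t=\e{\ii t\ad_D}$. We use the Lieb--Robinson bound in the following standard form \cite{LR,NSY1,NSY2}. There is $1\leq v\leq C$ such that, if $X\in\caB^+_{D_x(3R)}$ and $D,D'\supset D_x(d)$, then
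\begin{equation}
\label{LR}
\|\tau^D_t(X)-\tau^{D'}_t(X)\|\leq C\|X\|\e{v|t|-d},\qquad t\in\bbR.
\end{equation}
Its proof relies only on (a) and (c). We fix $c=1/(4v)$, and we define
\[
h_1(\nu)=\frac1{1+\e{-\nu}}=\frac12+\frac12\tanh\frac\nu2,\qquad h_2(\nu)=\frac2\nu\tanh\frac\nu2 .
\]

\begin{lemma}
\label{lem local}
Let $h\in\{h_1,h_2\}$, $X\in\caB^+_{D_x(R)}$, $d\geq R$, and $D,D'\supset D_x(d)$. Then $X^D(t)=\tau_t^D(h(\ad_D)X)$ belongs to $\caB_D^+$, and for real $t$,
\[
\|X^D(t)\|\leq C\|X\|,\qquad\|X^D(t)-X^{D'}(t)\|\leq C\|X\|\e{|t|/2-cd}.
\]
\end{lemma}

\begin{proof}
The function $h$ is analytic and bounded for $|{\rm Im}\,\nu|\leq\frac34$. So $h(\nu)=(1+\nu^2)\int f(t')\e{\ii t'\nu}\dd t'$ with $|f(t')|\leq C\e{-|t'|/2}$. Thus $X^D(t)=\int f(t')\tau^D_{t+t'}(X')\dd t'$, where $X'=(1+\ad_D^2)X$ is supported in $D_x(3R)$ and $\|X'\|\leq C\|X\|$. This gives the first bound, and the second one if $d<3R$. If $d\geq3R$, then $X'$ is the same for $D$ and $D'$. Interpolating \eqref{LR} with the trivial bound, we get $\|\tau^D_t(X')-\tau^{D'}_t(X')\|\leq C\|X\|\e{|t|/4-cd}$. It remains to integrate against $|f|$.
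\end{proof}

For each $A$, choose $x_A\in A$. By (d),
\[
\delta^a_\psi\Phi_A=\sum_{x\in A}(\psi(x)-\psi(x_A))\,\ii[S^a_x,\Phi_A].
\]
We expand each difference along a fixed shortest nearest-neighbor path, and obtain
\[
\delta^a_\psi H=\sum_e\nabla_e\psi\;I^a_e,
\]
where $I^a_e\in\caB^+_{D_e(R)}$ is hermitian and linear in $a$, and $\|I^a_e\|\leq C$. The \emph{currents} are the hermitian operators
\[
j^{a,d}_e=h_2(\ad_{D_e(d)})I_e^a\in\caB^+_{D_e(d)},\qquad d\geq R.
\]
They are constant for large $d$, and $j_e^{a,\infty}$ denotes the limit. By construction and by Lemma \ref{lem local},
\begin{equation}
\label{currents}
(j^{a,d}_e)^g=j^{{\rm Ad}_ga,d}_e,\qquad\|j^{a,d}_e\|\leq C,\qquad\|j^{a,d+1}_e-j^{a,d}_e\|\leq C\e{-cd}.
\end{equation}
In particular $\delta^aj_e^{b,d}=j_e^{[a,b],d}$. Since $[\frg,\frg]=\frg$, \emph{every current has zero average over $G$}.

Next, let $K^{a,D}_x(t)=\tau_t^D(h_1(\ad_D)S^a_x)$, an entire function of $t$. From $h_1(-\nu)=\e{-\nu}h_1(\nu)$ we get
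\begin{equation}
\label{adjoint}
K_x^{a,D}(t)^*=K_x^{a,D}(\bar t+\ii).
\end{equation}
For $K=K_x^{a,\bbZ^2}$ and real $t$, this says that $\e{-H}K(t)=K(t)^*\e{-H}$. That is,
\begin{equation}
\label{KMS}
\langle K(t)Z\rangle=\langle ZK(t)^*\rangle\qquad\text{for all }Z.
\end{equation}
Now let $\psi$ be real and supported in $D$, and let $K=\sum_x\psi(x)K^{a,D}_x(0)$. The formulas for $h_1$ and $h_2$ give
\begin{equation}
\label{algebraic}
2\ii(KZ-ZK^*)=\delta^a_\psi Z-\bigl(h_2(\ad_D)\,\delta^a_\psi H_D\bigr)\circ Z.
\end{equation}
Together with \eqref{KMS}, this yields the Ward identity
\begin{equation}
\label{Ward}
\langle\delta^a_\psi Z\rangle=\sum_e\nabla_e\psi\,\langle j_e^{a,\infty}\circ Z\rangle.
\end{equation}

\subsection*{Approximate KMS functionals}

Fix $z\in\bbZ^2$ and an integer $\ell\geq10^{10}R^2$, and let $D=D_z(10\ell)$. For a linear functional $\varphi$ on $\caB_D$, we denote by $\|\varphi\|_r$ the norm of its restriction to $\caB_{D_z(r)}$, and we set $\overline\varphi(X)=\varphi(\overline X)$. The violation of \eqref{KMS} is measured by
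\[
\Delta_t(\varphi)=\sup\bigl|\varphi\bigl(K^{a,D}_x(t)X-XK^{a,D}_x(t)^*\bigr)\bigr|,\qquad\Delta(\varphi)=\sup_{t\in\bbR}\e{-|t|/2}\Delta_t(\varphi).
\]
The first supremum is over $x\in D_z(4\ell)$, $|a|=1$, and $X\in\caB_D$ with $\|X\|\leq1$. These seminorms are invariant under $G$, so they do not increase when $\varphi$ is replaced by $\overline\varphi$.

\begin{lemma}
\label{lem Jordan}
If $\|\varphi\|_{10\ell}\leq1$ and $\Delta(\varphi)\leq1$, then $\varphi=\omega_1-\omega_2+\ii\omega_3-\ii\omega_4$, where the $\omega_k$ are positive, have norm at most $1$, and satisfy $\Delta_0(\omega_k)\leq C\Delta(\varphi)^{1/4}$.
\end{lemma}

\begin{proof}
Write $\varphi=\Tr(\varrho\,\cdot)$ with $\varrho\in\caB_D$, so that the trace norm satisfies $\|\varrho\|_1\leq1$. Then $\Delta_t(\varphi)$ is the supremum of the trace norms of
\[
E(t)=\varrho K(t)-K(t)^*\varrho,\qquad K=K^{a,D}_x.
\]
Replacing $\varrho$ by $\varrho^*$ turns $E$ into $-E^*$. We may therefore assume that $\varrho$ is hermitian. Let $\varrho=\varrho_+-\varrho_-$ be its decomposition into positive and negative parts. Let $\Pi$ be the support projection of $\varrho_+$, and $\Pi'=1-\Pi$. By symmetry, it is enough to treat $\varrho_+$.

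We have $\Pi E(t)\Pi'=\varrho_+K(t)\Pi'+\Pi K(t)^*\varrho_-$. Multiplying by $K(t)^*$ and using \eqref{adjoint}, we find that $\Tr(\Pi E(t)\Pi'K(t)^*)=m(t)+\Gamma(t)$, where
\[
m(t)=\Tr\bigl(\varrho_+K(t)\Pi'K(t)^*\bigr)\geq0,\qquad\Gamma(t)=\Tr\bigl(\Pi K(t+\ii)\varrho_-K(t+\ii)\bigr).
\]
The function $\Gamma$ is entire and bounded on horizontal strips. For real $t$, the operator $K(t+\frac\ii2)$ is hermitian, so $\Gamma(t-\frac\ii2)\geq0$. Since ${\rm Re}\cosh(t-\frac\ii2)>0$, a shift of the contour gives
\[
{\rm Re}\int_\bbR\frac{\Gamma(t)}{\cosh t}\dd t={\rm Re}\int_\bbR\frac{\Gamma(t-\frac\ii2)}{\cosh(t-\frac\ii2)}\dd t\geq0.
\]
Consequently,
\[
\int_\bbR\frac{m(t)}{\cosh t}\dd t\leq C\int_\bbR\frac{\|E(t)\|_1}{\cosh t}\dd t\leq C\Delta(\varphi).
\]
Lemma \ref{lem local}, applied to $S^a_x$ and to $[H_D,S^a_x]$, shows that $m$ and $|m'|$ are at most $C$. Hence $m(0)\leq C\Delta(\varphi)^{1/2}$. Finally, with $K=K(0)$,
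\[
\varrho_+K-K^*\varrho_+=\Pi E(0)\Pi+\varrho_+K\Pi'-\Pi'K^*\varrho_+ .
\]
By the Cauchy--Schwarz inequality, each of the last two terms has trace norm at most $m(0)^{1/2}$.
\end{proof}

\subsection*{The cost of a twist}

We now show that an approximate KMS functional is nearly invariant on a box ten times smaller.

\begin{proposition}
\label{prop twist}
Every linear functional $\varphi$ on $\caB_D$ satisfies
\[
\|\varphi-\overline\varphi\|_\ell\leq\frac C{\sqrt{\log\ell}}\,\|\varphi\|_{10\ell}+\ell^{100}\Delta(\varphi).
\]
\end{proposition}

\begin{proof}
We may assume that $\|\varphi\|_{10\ell}=1$ and $\Delta(\varphi)\leq2\ell^{-100}$. By Lemma \ref{lem Jordan}, Eq.\ \eqref{average}, and $[\frg,\frg]=\frg$, it suffices to prove that
\begin{equation}
\label{goal}
|\omega(\delta^{[a,b]}Y)|\leq\frac C{\sqrt{\log\ell}}\|Y\|,\qquad Y\in\caB_{D_z(\ell)}.
\end{equation}
Here $a,b$ belong to an orthonormal basis of $\frg$, and $\omega$ is a positive functional of norm at most $1$ with $\Delta_0(\omega)\leq C\ell^{-25}$.

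Let $r=\lceil\sqrt\ell\,\rceil$. In this proof we write $j_e^a=j_e^{a,r}$, and $j^a(u)=\sum_eu_ej^a_e$ for real functions $u$ on edges. Let $\psi$ be supported in $D_z(4\ell)$, with $|\psi|\leq C$. By \eqref{algebraic} and Lemma \ref{lem local}, for $Z\in\caB_D$,
\begin{equation}
\label{approx Ward}
\omega(\delta^a_\psi Z)=\omega\bigl(j^a(\nabla\psi)\circ Z\bigr)+O(\ell^{-23}\|Z\|).
\end{equation}
The same holds for $\overline\omega$. We will use \eqref{approx Ward} with $\|Z\|\leq C\ell^4$, in sums that have at most $C\ell^6$ terms and bounded coefficients. The accumulated errors are thus $O(1/\ell)$, and $\approx$ denotes equality up to such errors.

Expand the currents in the increments of \eqref{currents}. On an increment supported in $D_e(d)$, the map $\delta^a_\chi-\chi(e)\delta^a$ has norm at most $Cd^3\|\nabla\chi\|_\infty$. Increments with disjoint supports commute. Therefore
\begin{equation}
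\label{algebra}
\begin{split}
\delta^a_\chi j^b(u)&=j^{[a,b]}(\chi u)+O(\|\nabla\chi\|_\infty\|u\|_1),\\
[j^a(u),j^b(u')]&=O(\|u\|_1\|u'\|_\infty).
\end{split}
\end{equation}

\smallskip\noindent\emph{Step 1: Moment bounds.}
Set $\|Z\|_2=\overline\omega(Z^*Z)^{1/2}$. For $1\leq s\leq\ell$, an \emph{$s$-bump} is a real function $\psi$, supported in $D_z(4\ell)$ and in some box of radius $5s$, with $|\psi|\leq C$ and $|\nabla\psi|\leq C/s$. Given two $s$-bumps $\chi$ and $\psi$, let
\[
Q=j^a(\nabla\chi),\qquad P=j^b(\nabla\psi),\qquad W(\chi,\psi)=Q\circ P-\delta^a_\chi P.
\]
We claim that
\begin{equation}
\label{moments}
\|P\|_2\leq C,\qquad\|W(\chi,\psi)\|_2\leq C.
\end{equation}
Let $X=j^{[a,b]}(\chi\nabla\psi)$. In two dimensions, $s$-bumps satisfy $\|\nabla\psi\|_1\leq Cs$. So \eqref{algebra} shows that $[P,Q]$, $[X,P]$, $\delta^b_\psi P$, and $\delta^a_\chi P-X$ are all $O(1)$. First,
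\[
\|P^2\|_2^2=\overline\omega(P^4)\approx\overline\omega(\delta^b_\psi(P^3))\leq C\|P^2\|_2 .
\]
This bounds $\|P^2\|_2$ and $\|P\|_2$, and the same holds for $Q$. Next,
\[
\|PQ\|_2^2=\overline\omega(P^2Q^2)+\overline\omega([Q,P]PQ)+\overline\omega(P[Q,P]Q)\leq C(1+\|PQ\|_2).
\]
This bounds $\|PQ\|_2$ and $\|Q\circ P\|_2$. It remains to bound $\|X\|_2$. We have $\|X\|_2^2=\overline\omega(X\circ\delta^a_\chi P)+O(\|X\|_2)$, and the Leibniz rule and \eqref{approx Ward} give
\[
\overline\omega(X\circ\delta^a_\chi P)\approx\overline\omega\bigl(Q\circ(X\circ P)\bigr)-\overline\omega\bigl((\delta^a_\chi X)\circ P\bigr).
\]
The first term on the right is ${\rm Re}\,\overline\omega(QPX)+O(1)$, hence $O(1+\|X\|_2)$. In the second term, $\delta^a_\chi X=j^{a'}(\chi^2\nabla\psi)+O(1)$ with $a'=[a,[a,b]]$. Moreover,
\[
\overline\omega\bigl(j^{a'}(\chi^2\nabla\psi)\circ P\bigr)\approx\overline\omega\bigl(\delta^b_\psi j^{a'}(\chi^2\nabla\psi)\bigr)=\overline\omega\bigl(j^{[b,a']}(\psi\chi^2\nabla\psi)\bigr)+O(1).
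\]
This is $O(1)$, because $\overline\omega$ vanishes on currents. Thus $\|X\|_2^2\leq C(1+\|X\|_2)$, and \eqref{moments} follows.

Suppose now that $s\geq100r$ and that $\chi,\psi$ are supported in $D_p(5s)$. Then $Q$, $P$, and $W(\chi,\psi)$ are supported in $D_p(6s)$. If $Z$ is supported in $D\setminus D_p(6s)$, then $W(\chi,\psi)Z=Q\circ(PZ)-\delta^a_\chi(PZ)$. By \eqref{approx Ward},
\begin{equation}
\label{null}
\omega\bigl(W(\chi,\psi)Z\bigr)\approx0,\qquad\overline\omega\bigl(W(\chi,\psi)Z\bigr)\approx0.
\end{equation}

\smallskip\noindent\emph{Step 2: One representative of the twist for each scale.}
Let $\Theta$ equal $1$ on $D_z(2\ell)$, vanish outside $D_z(3\ell)$, and be affine in $d(\cdot,z)$ in between. Fix an integer $s$ with $100r\leq s\leq\ell/100$. The functions $\eta_p(x)=\prod_{i=1,2}(1-|x_i-p_i|/s)_+$, $p\in s\bbZ^2$, form a partition of unity. Define
\[
F(x,y)=(\Theta(y)-\Theta(x))\sum_{p,p':\ d(p,p')\leq4s}\eta_p(x)\eta_{p'}(y).
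\]
Then $F(x,y)=\Theta(y)-\Theta(x)$ whenever $d(x,y)\leq2s$. In each term, write $\Theta(y)-\Theta(x)$ as $(\Theta(y)-\Theta(p))-(\Theta(x)-\Theta(p))$, and discard the terms for which $\Theta$ is constant on $D_p(5s)$. This gives
\[
F(x,y)=\frac s\ell\sum_\alpha\chi_\alpha(x)\psi_\alpha(y),
\]
where $\chi_\alpha$ and $\psi_\alpha$ are $s$-bumps supported in a box $D_{p_\alpha}(5s)$. Each $p\in s\bbZ^2$ occurs as $p_\alpha$ at most $C$ times, and there are at most $C\ell^2/s^2$ terms. The boxes $D_{p_\alpha}(6s)$ are disjoint from $D_z(\ell)$.

Let $F_f(x)=\nabla_fF(x,\cdot)$ and $F_{ef}=\nabla_eF_f$. The function $F_f$ is constant, equal to $\nabla_f\Theta$, on $D_f(2s-1)$. It follows that $\delta^a_{F_f}j^b_f=\nabla_f\Theta\,j_f^{[a,b]}$. It also follows that $F_{ef}=0$ if $d(e,f)\leq2s-2$, so $j_e^a$ and $j^b_f$ commute whenever $F_{ef}\neq0$. With $W_\alpha=W(\chi_\alpha,\psi_\alpha)$, we obtain the identity
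\begin{equation}
\label{V}
V_s:=\sum_{e,f}F_{ef}\,j^a_ej^b_f=j^{[a,b]}(\nabla\Theta)+\frac s\ell\sum_\alpha W_\alpha .
\end{equation}
The operator $V_s$ is hermitian. For $Y$ as in \eqref{goal} with $\|Y\|\leq1$, Eqs.\ \eqref{approx Ward} and \eqref{null} give
\begin{equation}
\label{represent}
\omega(\delta^{[a,b]}Y)=\omega(\delta^{[a,b]}_\Theta Y)\approx\omega\bigl(j^{[a,b]}(\nabla\Theta)Y\bigr)\approx\omega(V_sY).
\end{equation}
By \eqref{null}, $\overline\omega(W_\alpha W_{\alpha'})\approx0$ if $d(p_\alpha,p_{\alpha'})>12s$. There are at most $C\ell^2/s^2$ other pairs, and each contributes at most $C$ by \eqref{moments}. Since $\Theta$ is an $\ell$-bump, we also have $\|j^{[a,b]}(\nabla\Theta)\|_2\leq C$. We conclude that
\begin{equation}
\label{diagonal}
\|V_s\|_2\leq C.
\end{equation}

\smallskip\noindent\emph{Step 3: Different scales are orthogonal.}
Let $s'\geq100s$ be another scale as in Step 2, with kernel $F'$. Suppose that $Z$ is supported in $D_f(s')$. Then $Z$ commutes with $\sum_eF'_{ef}j^a_e=j^a(\nabla F'_f)$, and $F'_f$ is constant on its support. Since $\overline\omega$ is invariant,
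\begin{equation}
\label{key}
\sum_eF'_{ef}\,\overline\omega(Zj^a_e)\approx\overline\omega(\delta^a_{F'_f}Z)=\nabla_f\Theta\;\overline\omega(\delta^aZ)=0.
\end{equation}
In the same way, $\sum_fF'_{ef}\,\overline\omega(Zj^b_f)\approx0$ if $Z$ is supported in $D_e(s')$.

Let $W_\alpha$ be one of the operators at scale $s$, and consider
\[
\overline\omega(W_\alpha V_{s'})=\sum_{e,f}F'_{ef}\,\overline\omega(W_\alpha j^a_ej^b_f).
\]
When $F'_{ef}\neq0$, at most one of $e,f$ lies in $D_{p_\alpha}(7s)$. For fixed $f$ in this box, the sum over $e$ is $\approx0$ by \eqref{key} with $Z=W_\alpha j^b_f$. The terms with $e$ in this box are treated symmetrically. All other terms are $\approx0$ by \eqref{null}. Hence $\overline\omega(W_\alpha V_{s'})\approx0$. Furthermore, with $\delta=\delta_\Theta^{[a,b]}$,
\[
\overline\omega\bigl(j^{[a,b]}(\nabla\Theta)\circ V_{s'}\bigr)\approx\overline\omega(\delta V_{s'})=\sum_{e,f}F'_{ef}\,\overline\omega\bigl((\delta j^a_e)j^b_f+j^a_e(\delta j^b_f)\bigr)\approx0,
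\]
again by \eqref{key} and its symmetric version. In view of \eqref{V}, we have shown that
\begin{equation}
\label{orthogonal}
\overline\omega(V_s\circ V_{s'})\approx0.
\end{equation}

\smallskip\noindent\emph{Step 4: Averaging over scales.}
Let $s_k=100^kr$ for $k=1,\dots,n$, where $n$ is maximal with $s_n\leq\ell/100$. Then $n\geq(\log\ell)/C$. Set $V^{ab}=\frac1n\sum_kV_{s_k}$. By \eqref{diagonal} and \eqref{orthogonal}, $\overline\omega((V^{ab})^2)\leq C/\log\ell$. The sum of $(V^{ab})^2$ over all basis elements $a,b$ is invariant under $G$, by \eqref{currents}. So it has the same expectation under $\omega$ and $\overline\omega$, and $\omega((V^{ab})^2)\leq C/\log\ell$. Now average \eqref{represent} over $k$ and use the Cauchy--Schwarz inequality. This proves \eqref{goal}.
\end{proof}

\subsection*{From a small twist cost to exponential decay}

Fix a nonempty finite set $A'$ and $O'\in\caB_{A'}$ with $\|O'\|\leq1$ and $\overline{O'}=0$. Define
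\[
N(A)=\sup\bigl\{|\langle YO'\rangle|:\ Y\in\caB_A,\ \|Y\|\leq1\bigr\}\qquad\text{if }A\cap A'=\emptyset,
\]
and $N(A)=1$ otherwise. This quantity increases with $A$ and is at most $1$.

\begin{proposition}
\label{prop current}
There is an integer $w_0\leq\e{C}$ with the following property. Let $w\geq w_0$ be an integer, and suppose that $A$, $A'$, and $D_z(w)$ are disjoint. Let $Y\in\caB_A$ with $\|Y\|\leq1$, and let $e$ be an edge incident to $z$. Then
\[
|\langle j^{a,\infty}_e\circ(YO')\rangle|\leq Cw^{-3}\caN,\qquad\caN=\sup_{d\geq w}\e{-c(d-w)/4}N(A\cup D_z(d)),
\]
the supremum being over integers.
\end{proposition}

\begin{proof}
Let $Z=YO'$. For any integer $d\geq0$, $X\in\caB_{D_z(d)}$, and $T\in\caB^+_{D_z(d)}$, we have
\begin{equation}
\label{tail}
|\langle TXZ\rangle|,\ |\langle XZT\rangle|\ \leq\ \|T\|\,\|X\|\,N(A\cup D_z(d))\leq\|T\|\,\|X\|\e{cd/4}\caN.
\end{equation}
Indeed, either $D_z(d)$ meets $A'$ and the first inequality is trivial, or $T$ commutes with $O'$.

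Let $\varphi_0(X)=\langle XZ\rangle$. We estimate $\Delta(\varphi_0)$ on $D=D_z(10\ell)$, for $\sqrt w\leq\ell\leq w/10$. The operator $K=K^{a,D}_x(t)$ commutes with $Z$, so
\[
\varphi_0(KX-XK^*)=\langle KXZ\rangle-\langle XZK^*\rangle.
\]
By \eqref{KMS}, the right side vanishes if $K$ is replaced by $K_x^{a,\bbZ^2}(t)$. The difference between these two operators is the sum over $d\geq10\ell$ of
\[
K_x^{a,D_z(d+1)}(t)-K_x^{a,D_z(d)}(t).
\]
By Lemma \ref{lem local}, this increment lies in $\caB^+_{D_z(d+1)}$ and has norm at most $C\e{|t|/2-cd/2}$. So \eqref{tail} gives $\Delta(\varphi_0)\leq C\e{-c\ell}\caN$.

We apply Proposition \ref{prop twist} to $\varphi=\varphi_0-\overline{\varphi_0}$, which satisfies $\overline\varphi=0$. For a suitable $w_0\leq\e{C}$, we get
\[
\|\varphi\|_\ell\leq10^{-6}\|\varphi\|_{10\ell}+Cw^{-3}\caN,\qquad\sqrt w\leq\ell\leq w/10.
\]
Starting from $\ell_0=\lceil\sqrt w\,\rceil$, we can iterate $k$ times, where $10^k\geq\sqrt w/20$. Since $\|\varphi\|_w\leq2\caN$, it follows that $\|\varphi\|_{\ell_0}\leq Cw^{-3}\caN$.

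The current $j=j_e^{a,\ell_0-1}$ is supported in $D_z(\ell_0)$ and has zero average. Therefore $|\langle j\circ Z\rangle|=|\varphi(j)|\leq Cw^{-3}\caN$. By \eqref{currents} and \eqref{tail}, the remainder $j_e^{a,\infty}-j$ contributes at most $C\e{-c\ell_0/2}\caN\leq Cw^{-3}\caN$.
\end{proof}

The plan is to apply the Ward identity on a contour around $A$, use Proposition \ref{prop current} for each edge of the contour, and repeat. Each step adds a box to $A$. We let a front advance towards $A'$ at each step. The older boxes then fall behind the front, and the contour can avoid them by a wide margin.

\begin{proof}[Proof of Theorem \ref{thm general}]
Let $L\geq\max(100,30w_0,40/c)$ be an integer, to be chosen below. For $k\in\bbZ$, define the depth of a site by $t(y)=d(y,A')-k$. We call a set $A$ \emph{$k$-admissible} if there are sites $z_0,\dots,z_n$ whose depths $t_i=t(z_i)$ satisfy
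\[
t_i\geq L+i,\qquad A\subset\bigcup_{i=0}^nD_{z_i}(t_i/10).
\]
We prove by induction on $k$ that
\begin{equation}
\label{induction}
N(A)\leq\e{-k/L}\qquad\text{for every $k$-admissible set }A.
\end{equation}

This is trivial for $k\leq0$, so let $k\geq1$. The set $U=\bigcup_iD_{z_i}(t_i/2)$ contains $A$ and is disjoint from $A'$. Let $\partial U$ be the set of edges with exactly one endpoint in $U$. The Gibbs state is invariant, so $\langle\overline YO'\rangle=\langle\overline Y\;\overline{O'}\rangle=0$ for all $Y$. For $Y\in\caB_A$ we also have $(\delta^aY)O'=\delta^a_{1_U}(YO')$. Eqs.\ \eqref{average} and \eqref{Ward} then give
\begin{equation}
\label{contour}
N(A)\leq C\sup_{a,Y}\sum_{e\in\partial U}|\langle j_e^{a,\infty}\circ(YO')\rangle|,
\end{equation}
where $|a|=1$, $Y\in\caB_A$, and $\|Y\|\leq1$.

Consider $e\in\partial U$, and let $z$ be its endpoint outside $U$. Choose $m$ such that the other endpoint lies in $D_{z_m}(t_m/2)$. Each index $m$ is chosen by at most $8t_m$ edges. Since $t(z)\geq t_m/2-1$, we have
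\[
w:=\lfloor t(z)/10\rfloor\geq t_m/30\geq w_0.
\]
For every $i$ we have $d(z,z_i)>t_i/2$, and hence $t(z)\leq t_i+d(z,z_i)<3d(z,z_i)$. It follows that $w+t_i/10<d(z,z_i)$. So $D_z(w)$ is disjoint from $A$. It is also disjoint from $A'$, because $d(z,A')>w$. Proposition \ref{prop current} thus applies.

For $d\geq w$, let $k'=k-L-10(d-w)$. Passing from $k$ to $k'$ increases all depths by at least $L$, and the new depth of $z$ is at least $10d$. Hence $A\cup D_z(d)$ is $k'$-admissible, with the sequence $z,z_0,\dots,z_n$. By the induction hypothesis and $10/L\leq c/4$,
\[
\caN\leq\sup_{d\geq w}\e{-c(d-w)/4}\e{-k/L+1+10(d-w)/L}\leq\e{1-k/L}.
\]
Inserting these estimates in \eqref{contour}, we find that
\[
N(A)\leq C\e{-k/L}\sum_{m=0}^nt_m^{-2}\leq C\e{-k/L}\sum_{m\geq0}(L+m)^{-2}\leq\frac CL\e{-k/L}.
\]
The last constant does not depend on $L$. So \eqref{induction} holds for some $L\leq\e{C}$, and this $L$ is independent of $A'$ and $O'$.

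It remains to obtain the prefactor in \eqref{main}. Let $Z$ be supported in a finite set $A''$, and let $X\in\caB_{D_x(d)}$ satisfy $\overline X=0$. Then $\langle XZ\rangle=\langle X(Z-\overline Z)\rangle$. Relative to $A''$, the box $D_x(d)$ is $k$-admissible for $k=d(x,A'')-L-10d$. We apply \eqref{induction} to $X,Z$ and to their adjoints, and get
\[
|\langle X\circ Z\rangle|\leq2\|X\|\,\|Z\|\e{1+10d/L-d(x,A'')/L}.
\]
Summing over the increments in \eqref{currents} yields
\begin{equation}
\label{current decay}
|\langle j_e^{a,\infty}\circ Z\rangle|\leq C\|Z\|\e{-d(e,A'')/L}.
\end{equation}

Now let $O\in\caB_A$ and $O'\in\caB_{A'}$ be arbitrary, and let $\rho=d(A,A')$. We may assume that $\rho\geq1$. The set $U=\{y:d(y,A)\leq\rho/2\}$ has at most $4|A|(\rho+1)$ boundary edges, each at distance at least $\rho/2-1$ from $A''=A\cup A'$. Combining \eqref{average}, \eqref{Ward}, and \eqref{current decay}, we obtain
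\[
|\langle(O-\overline O)O'\rangle|\leq C|A|\,\rho\e{-\rho/(2L)}\|O\|\,\|O'\|\leq CL\,|A|\e{-\rho/(4L)}\|O\|\,\|O'\|.
\]
Since $\langle\overline OO'\rangle=\langle\overline O\;\overline{O'}\rangle$ and $L\leq\e{C}$, this proves \eqref{main}.
\end{proof}

\section{Applications of the general theorem}
\label{sec proofs}

In each example, assumptions (a)--(c) are immediate. We only have to identify the group and check that the observable at $x$ has zero average.

\begin{proof}[Proof of Theorem \ref{thm spins}]
The interactions in \eqref{H spins} are invariant under the spin-$s$ representation of $G={\rm SU}(2)$. This representation is irreducible. By Schur's lemma, $\overline{O_x}$ is a multiple of the identity, and it vanishes if $O_x$ is traceless. Theorem \ref{thm general} applies with $A=\{x\}$ and $A'=\{y\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm loops}]
On $\bbC^\theta\otimes\bbC^\theta$, let $T$ exchange the two factors, and let $Q=|\Omega\rangle\langle\Omega|$ with $\Omega=\sum_{k=1}^\theta e_k\otimes e_k$. Consider
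\[
H_\Lambda=-\sum_{\{x,y\}\in\caE}\bigl(uT_{xy}+(1-u)Q_{xy}-1\bigr).
\]
It is proved in \cite{Uel} that, with $2s+1=\theta$,
\[
\langle\caS^3_x\caS^3_y\rangle=\tfrac1{12}(\theta^2-1)\,\bbP(x\leftrightarrow y).
\]
For unitary $g$, the operator $T$ commutes with $g\otimes g$, and $Q$ commutes with $g\otimes\bar g$. If $\theta\geq3$, we take $G={\rm SO}(\theta)$, which is semisimple. If $\theta=2$ and $u=1$, we take $G={\rm SU}(2)$. If $\theta=2$ and $u=0$, we let SU(2) act by $g$ on one sublattice and by $\bar g$ on the other. In all cases the one-site representation is irreducible, so $\overline{\caS^3_x}=0$. The claim follows from Theorem \ref{thm general}, after increasing $C_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm Hubbard} and \ref{thm tJ}]
The interactions are even, and they are invariant under the SU(2) generated by the even operators $\vec\caS_x$. The operator $c^\dagger_{\uparrow,x}c_{\downarrow,x}$ belongs to a spin-$1$ multiplet and $c^\dagger_{\sigma,x}$ to a spin-$\frac12$ multiplet. Both have zero average, which gives \eqref{fermion bound}.

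Under the additional assumptions of Theorem \ref{thm Hubbard}, each interaction in \eqref{H Hubbard} is invariant under a second SU(2) \cite{YZ}. It is generated by $\pm c^\dagger_{\uparrow,x}c^\dagger_{\downarrow,x}$, its adjoint, and $\frac12(n_x-1)$, where the sign depends on the sublattice. The pair operator is a complex combination of the hermitian generators, so its average over this group vanishes.
\end{proof}

We end with the classical counterpart of Theorem \ref{thm general}. Let $G$ act smoothly on a compact manifold $\Sigma$, preserving the a priori probability measure of each spin. Let $\caB_A=\caB_A^+$ be the continuous functions of the spins in $A\cap\Lambda$, with the supremum norm.

\begin{theorem}
\label{thm classical}
Suppose that the interactions $\Phi_A$ are smooth, real, and $G$-invariant, with range at most $R$ and $C^2$ norm at most $M$. Then \eqref{main} holds, with $C_0$ depending also on the $G$-manifold $\Sigma$.
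\end{theorem}

\begin{proof}
Let $\delta^a_\psi$ be the vector field that rotates the spin at $x$ with velocity $\psi(x)a$. By density, it is enough to consider smooth observables. Take $j_e^{a,d}=I^a_e$ for all $d\geq R$. Then \eqref{currents} is immediate, \eqref{algebra} follows from the $C^2$ bound, and \eqref{Ward} is integration by parts.

Lemma \ref{lem Jordan} is replaced by the following observation. Let $H'$ be the sum of the interactions that meet $D_z(4\ell)$. Consider complex measures on the spins of $D$ with density $f\e{-H'}$, where $f$ does not depend on the spins in $D_z(4\ell)$. They satisfy \eqref{approx Ward} with no error. This class is stable under averaging over $G$, and under taking real, imaginary, positive, and negative parts. So the proof of Proposition \ref{prop twist} applies to it, with no term $\Delta(\varphi)$. The restriction to $D$ of the functional $\varphi$ in the proof of Proposition \ref{prop current} belongs to this class. The rest of the argument is unchanged.
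\end{proof}

For $\Sigma=\bbR{\rm P}^2$ and $\Sigma=\bbR{\rm P}^3$, with $G={\rm SO}(3)$ and $G={\rm SO}(4)$ respectively, this improves the bound of \cite{Osh} on quadrupolar correlations to an exponential one.

\end{document}
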